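\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title[First-order transitions with pair interactions]{First-order phase transitions in continuum gases with pair interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider particles in dimension $d\geq2$ interacting through a pair potential made of a hard core and a weak attraction of long but finite range. We prove that the density jumps at some value of the chemical potential, for classical particles as well as for bosons and fermions. This was known in the van der Waals limit of infinite range. The proof needs nothing from the short range system beyond the existence of its pressure: cluster expansions are replaced by the strong subadditivity of entropy. The same method yields interactions for which the fluid-solid transition of Gross-Pitaevskii theory is of first order.
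\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a gas of identical particles in $\R^d$, $d\geq2$, with the pair interaction
\begin{equation}\label{eq:w}
w_\gamma(x)=v(x)-\alpha J_\gamma(x),\qquad J_\gamma(x)=\gamma^dJ(\gamma x),
\end{equation}
where
$$\boxed{\gamma>0}$$
is small but fixed. Here $v$ is a short range potential with a hard core, $J\geq0$ has compact support and integral one, and $\alpha>0$. The particles may be classical, bosonic or fermionic. Our goal is to show that this gas has a \emph{first-order phase transition}: its pressure $p_\gamma(\mu)$ has a corner, so that the density is a discontinuous function of the chemical potential $\mu$.

\subsubsection*{\textbf{The van der Waals limit}}
Let $f(\rho)$ be the free energy per unit volume of the \emph{reference system}, whose interaction is $v$ alone. Following Kac, Uhlenbeck and Hemmer~\cite{KUH}, Lebowitz and Penrose~\cite{LP} proved that
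\begin{equation}\label{eq:LP}
\lim_{\gamma\to0}p_\gamma(\mu)=\max_{\rho\geq0}\Big\{\mu\rho+\frac\alpha2\rho^2-f(\rho)\Big\},
\end{equation}
and Lieb~\cite{Lieb} extended this to quantum particles. The right side has a corner as soon as $f(\rho)-\alpha\rho^2/2$ is not convex. This does not imply a transition at any $\gamma>0$. Indeed~\eqref{eq:LP} also holds in dimension one, where a classical gas with finite range forces has an analytic pressure~\cite{Ruelle}.

\subsubsection*{\textbf{Attractions of finite range}}
Whether the transition of~\eqref{eq:w} survives at $\gamma>0$ is a long-standing question~\cite{LMP,Presutti}. For Ising spins it does~\cite{CP,BZ}. In the continuum, the results we know of concern other models. Ruelle~\cite{Ruelle71} treated the Widom-Rowlinson model, which has a symmetry between two species. Lebowitz, Mazel and Presutti~\cite{LMP} obtained a liquid-vapor transition after replacing the hard core by a long range \emph{four-body} repulsion. A small hard core can be added to their model~\cite{PT}, and there is a quantum version with Boltzmann statistics~\cite{BKMP}. Pair potentials with very slowly decaying tails appear in~\cite{Israel,Johansson}. Closest to our work, He, Jauslin, Lebowitz and Peled~\cite{HJLP} used reflection positivity to treat a classical variant of~\eqref{eq:w} in which space is cut into boxes, $v$ acts only within a box, and the attraction is constant on pairs of boxes.

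The obstacle is the dense phase. Pirogov-Sinai theory~\cite{PS,Zahradnik} compares the partition functions of the two phases in domains of arbitrary shape, up to errors smaller than the surface tension. This is usually done with a cluster expansion or a uniqueness criterion, and neither is available for dense hard spheres.

\subsubsection*{\textbf{Gross-Pitaevskii theory}}
Our starting point was the same question in the mean-field theory of the Bose gas. Lewin and Nam~\cite{LN} proved that the constant solution of $(-\Delta+w*|u|^2)u=\mu u$ stops being a ground state at a finite $\mu_c$ whenever $\widehat w$ changes sign. They asked for the order of this fluid-solid transition. Simulations indicate a density jump in the plane~\cite{MMCP}. Here too the difficulty is that almost nothing is known about the dense phase.

\subsubsection*{\textbf{Main contributions}}
We prove that~\eqref{eq:w} has a first-order transition for all small $\gamma>0$ whenever the maximum in~\eqref{eq:LP} is attained at exactly two densities. At each temperature, this covers all but countably many of the values of $\alpha$ for which $f(\rho)-\alpha\rho^2/2$ is not convex. To our knowledge this is the first such result for the model~\eqref{eq:w}, classical or quantum. We also obtain first-order freezing in Gross-Pitaevskii theory for a class of interactions.

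Two observations replace the missing expansions. First, strong subadditivity bounds the partition function of \emph{any} domain from above by the exact bulk pressure. The error consists of a microscopic surface term and of a density covariance across the boundary, and both are small compared with the surface tension. This is related to the area law for mutual information~\cite{WVHC}. Second, upper bounds suffice. We use two equilibrium states, each almost pure, to control the contours of a third one in which the phases have equal weights. An induction on the size of the contours then forces the three chemical potentials to coincide. The idea of excluding intermediate densities, rather than constructing the phases, goes back to arguments based on reflection positivity~\cite{KS}.

We state the results in the next section and prove them in the remaining ones.

\section{Main results}

\subsection{The model}

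\begin{assumption}[Interaction]\label{ass}
The potential $v$ is even and measurable. It equals $+\infty$ for $|x|<1$ and satisfies $|v(x)|\leq C|x|^{-s}$ for $|x|\geq1$, with $s>d+1$. The function $J\geq0$ is even, bounded, compactly supported and Riemann integrable. It has integral one and is bounded below by a positive constant near the origin.
\end{assumption}

In the quantum case the Hamiltonian is
$$H=\sum_{i=1}^N-\Delta_{x_i}+\sum_{i<j}w_\gamma(x_i-x_j).$$
It acts on the bosonic or fermionic Fock space, with Dirichlet conditions on the hard cores, and the temperature is $T\geq0$. In the classical case we drop the kinetic energy, use the measure $dx_1\cdots dx_N/N!$, and take $T>0$. The pressure is
$$p_\gamma(\mu)=\lim_{L\to\infty}\frac{T}{L^d}\log\operatorname{Tr}e^{-(H-\mu N)/T},$$
in a cube of side $L$, with the usual meaning at $T=0$. The limit exists and is the same for Dirichlet and periodic boundary conditions (see~\cite{Ruelle}; this also follows from Lemma~\ref{lem:loc} below). It is convex in $\mu$. Its one-sided derivatives $\partial_\pm p_\gamma$ are the extreme equilibrium densities.

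We write $p_0$ for the pressure of the reference system, and
$$f(\rho):=\sup_{\lambda\in\R}\{\lambda\rho-p_0(\lambda)\}.$$
This function is convex, lower semi-continuous, and infinite beyond close packing.

\begin{definition}[Coexistence point]\label{def}
The pair $(\alpha,\mu_*)$ is a \emph{coexistence point} if $\rho\mapsto f(\rho)-\frac\alpha2\rho^2-\mu_*\rho$ has exactly two minimizers $\rho_-<\rho_+$.
\end{definition}

\begin{lemma}[Phase rule]\label{lem:rule}
The number $\alpha_c:=\sup\{\alpha\geq0: f-\frac\alpha2\rho^2\text{ is convex}\}$ is finite. For all but countably many $\alpha>\alpha_c$, there is a coexistence point $(\alpha,\mu_*)$.
\end{lemma}

\begin{proof}
The function $f$ is finite on some interval, so midpoint convexity fails for large $\alpha$. For $\alpha>\alpha_c$, the convex envelope of $f-\frac\alpha2\rho^2$ has an affine piece, which gives a $\mu_*$ with at least two minimizers. Suppose there are three, $\rho_1,\rho_2,\rho_3$. The right side of~\eqref{eq:LP} is convex in $(\mu,\alpha)$, and its subdifferential at $(\mu_*,\alpha)$ contains the non-degenerate triangle with vertices $(\rho_i,\rho_i^2/2)$. Subdifferentials at distinct points have disjoint interiors. Hence this happens at only countably many points.
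\end{proof}

\subsection{The density jump}

The following is our main result.

\begin{theorem}[First-order transition]\label{thm:main}
Let $d\geq2$ and let $v,J$ satisfy Assumption~\ref{ass}. Consider classical particles at $T>0$, or bosons or fermions at $T\geq0$. Let $(\alpha,\mu_*)$ be a coexistence point, with densities $\rho_-<\rho_+$. For every $\zeta>0$ there is $\gamma_0>0$ such that, for all $0<\gamma<\gamma_0$, there is a chemical potential $\mu_\gamma$ with
$$|\mu_\gamma-\mu_*|\leq\zeta,\qquad|\partial_-p_\gamma(\mu_\gamma)-\rho_-|\leq\zeta,\qquad|\partial_+p_\gamma(\mu_\gamma)-\rho_+|\leq\zeta.$$
If $T>0$, the conclusion holds with the same $\gamma_0$ at all temperatures in a neighborhood of $T$.
\end{theorem}

The proof occupies Sections~\ref{sec:domains}--\ref{sec:contours}. It also shows that, on a torus of volume $V$, the mean density goes from $\rho_-+\zeta$ to $\rho_+-\zeta$ within an interval of chemical potentials of length $O(1/V)$.

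The reference system may have phase transitions of its own, and either phase may be crystalline or superfluid. In return, the theorem says nothing about the structure of the phases, and $\gamma_0$ is not explicit. Taking for $v$ a pure hard core and for $J$ the normalized indicator function of the unit ball, we obtain the following.

\begin{corollary}[Square well fluid]
Let $d\geq2$ and $T>0$, and fix any of the three statistics. For all but countably many $\alpha>\alpha_c$, and all large enough $r$, the gas with the pair potential
$$w(x)=\begin{cases}+\infty&\text{for }|x|<1,\\-\alpha/|B(0,r)|&\text{for }1\leq|x|<r,\\0&\text{for }|x|\geq r,\end{cases}$$
has a first-order transition at every temperature in a neighborhood of $T$.
\end{corollary}

\subsection{Freezing in Gross-Pitaevskii theory}\label{sec:GPresults}

We write $D_w(\xi,\xi')=\iint w(x-y)\,d\xi(x)\,d\xi'(y)$, and call $w$ \emph{stable} if $D_w(\xi,\xi)\geq0$ for all $0\leq\xi\in L^2$. In Gross-Pitaevskii (GP) theory, $-p(\mu)$ is the minimum per unit volume of
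$$\int|\nabla u|^2+\frac12D_w(|u|^2,|u|^2)-\mu\int|u|^2$$
in the thermodynamic limit. We use the following facts from~\cite[Secs.~2.4--2.5]{LN}, valid for the potentials below. The energy per unit volume $e_w(\rho)$ at density $\rho$ is convex, and is the Legendre transform of $p$. There is $\rho_c(w)\in(0,\infty]$ such that each of the following is equivalent to $\rho\leq\rho_c(w)$:
\begin{itemize}
\item $e_w(\rho)=\frac12\rho^2\int w$;
\item $p(\mu)=\mu^2/(2\int w)$ at $\mu=\rho\int w$;
\item the constant $\sqrt\rho$ is an infinite ground state, that is,
\begin{equation}\label{eq:fluid}
\int|\nabla u|^2+\frac12D_w(u^2-\rho,u^2-\rho)\geq0
\end{equation}
for all $u\geq0$ equal to $\sqrt\rho$ outside of a bounded set.
\end{itemize}
The fluid-solid transition takes place at $\mu_c(w)=\rho_c(w)\int w$.

\begin{theorem}[First-order freezing]\label{thm:GP}
Let $d\geq2$ and $v=a\delta_0-h$, where $a>0$ and $h$ is even, bounded and compactly supported. Assume that $v-\alpha'\delta_0$ is stable for some $\alpha'>\alpha>0$. Let $J$ be as in Assumption~\ref{ass}, with $\widehat J\geq0$. Assume that $(\alpha,\mu_*)$ is a coexistence point for $f=e_v$, and that $0<\rho_-<\rho_c(v)$. Then, for $\gamma$ small enough, the density of the GP theory with interaction $w_\gamma$ jumps at $\mu_c(w_\gamma)$. Its left and right limits there converge to $\rho_-$ and $\rho_+$ as $\gamma\to0$.
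\end{theorem}

\begin{proposition}[Examples]\label{prop:ex}
In every dimension $d\geq2$, there exist $v$ and $\alpha$ satisfying the assumptions of Theorem~\ref{thm:GP}.
\end{proposition}

Both statements are proved in Section~\ref{sec:GP}. They answer the question of~\cite{LN} for these interactions only. Our examples have hexagonal symmetry and are not radial, and the order of the transition for the purely repulsive step potential remains open.

\section{Bounds in arbitrary domains}\label{sec:domains}

\subsection{Localization}

We work on a torus $\T$ of integer side $L$ and volume $V=L^d$, with periodized potentials. A \emph{state} $\Gamma$ is a probability density on configurations (classical case), or a density matrix on Fock space commuting with $N$ (quantum case). It respects the hard core. The random measure $\omega=\sum_i\delta_{x_i}$ records the positions, and $\av{\cdot}$ denotes expectations. The \emph{reference free energy} $\cF(\Gamma)$ is the kinetic energy, plus the energy of the interaction $v$, minus $TS(\Gamma)$.

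We treat a third case at the same time. In the \emph{GP case}, $v$ is as in Theorem~\ref{thm:GP} and $T=0$. A state is a probability measure on $\{u\in H^1(\T):0\leq u\leq u_{\max}\}$, we set $\omega=u^2dx$, and $\cF$ is the mean GP energy. The constraint will be removed in Section~\ref{sec:GP}. In all three cases, $\omega$ gives a bounded mass to every unit cube.

A \emph{domain} $\Lambda$ is a union of cubes of the unit grid. We write $\partial\Lambda$ for the set of points within sup-distance $4$ of its boundary. A state is \emph{in} $\Lambda$ if $\omega$ is supported at distance at least $1$ from $\Lambda^c$. For a function $U$ of $\omega$ we set
$$F_\Lambda[U]:=\inf_{\Gamma\text{ in }\Lambda}\big\{\cF(\Gamma)+\av{U}_\Gamma\big\},\qquad F:=F_\T.$$
This is concave and non-decreasing in $U$. The constants $C,c>0$ below do not depend on $\gamma$, $L$ or the domains. All our functions $U$ are $C$-Lipschitz for the total variation norm.

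\begin{lemma}[Localization]\label{lem:loc}
To every state $\Gamma$ and domain $\Lambda$ one can associate a state $\Gamma_\Lambda$ in $\Lambda$, so that the following hold.

\smallskip\noindent{\rm(i)} The measure $\omega$ under $\Gamma_\Lambda$ can be coupled with $\1_\Lambda\omega$ under $\Gamma$ so that they agree outside of $\partial\Lambda$.

\smallskip\noindent{\rm(ii)} If the $\Lambda_i$ partition $\T$, then $\cF(\Gamma)\geq\sum_i\big(\cF(\Gamma_{\Lambda_i})-C|\partial\Lambda_i|\big)$.

\smallskip\noindent{\rm(iii)} If $\Gamma$ is translation-invariant, then
$$\cF(\Gamma_\Lambda)\leq\frac{|\Lambda|}V\cF(\Gamma)+C|\partial\Lambda|.$$

\smallskip\noindent{\rm(iv)} Given states $\Gamma_i$ in disjoint domains $\Lambda_i$, their product has free energy at most $\sum_i\big(\cF(\Gamma_i)+C|\partial\Lambda_i|\big)$. Under the product, the $\1_{\Lambda_i}\omega$ are independent.
\end{lemma}

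\begin{proof}
Let $\sum_z\theta_z^2=1$ be a partition of unity indexed by the unit cubes, made of the translates of one function. In the classical case $\theta_z$ is the indicator function of the cube $z$. Otherwise it is smooth and supported within distance $1$ of that cube. For a set $E$ of cubes let $\chi_E=(\sum_{z\in E}\theta_z^2)^{1/2}$.

We define $\Gamma^E$ as the restriction of $\Gamma$ to $E$ in the classical case, and as the law of $\chi_Eu$ in the GP case. In the quantum case it is the localization of $\Gamma$ by $\chi_E$ in Fock space~\cite[App.~A]{HLS}. Its one-particle density matrix is that of $\Gamma$ multiplied by $\chi_E$ on both sides. Its positions are obtained by keeping each particle independently with probability $\chi_E(x_i)^2$. For all three statistics, the function $S(E):=S(\Gamma^E)$ vanishes on the empty set and is strongly subadditive~\cite{LR,HLS}:
$$S(E\cup E')+S(E\cap E')\leq S(E)+S(E').$$
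Let $\Lambda^\circ$ consist of the cubes at distance at least $2$ from $\Lambda^c$, and put $\Gamma_\Lambda:=\Gamma^{\Lambda^\circ}$. Then (i) is clear.

Since $s>d+1$, the interaction through $v$ between $\Lambda$ and $\Lambda^c$ is at most $C|\partial\Lambda|$ in absolute value. So is the energy of the particles in $\partial\Lambda$. This proves (iv), and it takes care of the interaction energy in (ii) and (iii).

If $t$ and $n$ denote the kinetic energy density and the density of $\Gamma$, the kinetic energy of $\Gamma^E$ is
\begin{equation}\label{eq:IMS}
\int\chi_E^2\,t+\int|\nabla\chi_E|^2n+\frac12\int\nabla\chi_E^2\cdot\nabla n.
\end{equation}
For (ii) we sum this over the sets $\Lambda_i^\circ$ and the set $E_0$ of all remaining cubes. The last terms cancel, and the middle ones add up to at most $C\sum_i|\partial\Lambda_i|$. We then use the subadditivity of $S$. The kinetic energy of $\Gamma^{E_0}$ minus $TS(E_0)$ is at least $-C|E_0|$. This follows from Neumann bracketing in unit cubes, each of which holds a bounded number of particles.

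In (iii) the densities $t$ and $n$ are constant, and $\int\chi_E^2=|E|$. It remains to prove Shearer's inequality~\cite{CGFS} in the form
\begin{equation}\label{eq:Shearer}
S(E)\geq\frac{|E|}VS(\Gamma).
\end{equation}
Order the cubes in any way, and let $S_z:=S(\{y\leq z\})-S(\{y<z\})$. Strong subadditivity gives $S(E)\geq\sum_{z\in E}S_z$. We apply this to the $V$ translates of $E$. They all have the same entropy and cover each cube $|E|$ times. Since $\sum_zS_z=S(\Gamma)$, we obtain~\eqref{eq:Shearer}. Finally, replacing $|\Lambda^\circ|$ by $|\Lambda|$ costs at most $C|\partial\Lambda|$, because $\cF\geq-CV$.
\end{proof}

By (i) and (ii), every partition of $\T$ satisfies
\begin{equation}\label{eq:split}
F\Big[\sum_iU_i(\1_{\Lambda_i}\omega)\Big]\geq\sum_i\big(F_{\Lambda_i}[U_i]-C|\partial\Lambda_i|\big).
\end{equation}

\subsection{The partition function of a domain}

We abbreviate $D=D_{J_\gamma}$ and set
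$$U^\mu:=-\frac\alpha2D(\omega,\omega)-\mu\,\omega(\T),\qquad p_L(\mu):=-\frac{F[U^\mu]}V.$$
For particles, the diagonal terms of $D$ only shift $\mu$ by $O(\gamma^d)$, which we ignore. An \emph{equilibrium state} at $\mu$ is a translation-invariant minimizer for $F[U^\mu]$. The densities of equilibrium states are exactly the subgradients of the convex function $p_L$ at $\mu$. At $T=0$ one takes mixtures of translates of ground states.

Given a density $\bar\rho$, we write $\xi=\omega-\bar\rho\,dx$ and define
\begin{equation}\label{eq:UL}
U_\Lambda:=-\frac\alpha2D(\1_\Lambda\xi,\1_\Lambda\xi)-(\mu+\alpha\bar\rho)\,\omega(\Lambda)+\frac\alpha2\bar\rho^2|\Lambda|.
\end{equation}
Up to a constant, this is the energy in $\Lambda$ when the outside is filled with the uniform density $\bar\rho$. Note that $U_\T=U^\mu$.

\begin{proposition}[Bound by the exact pressure]\label{prop:domain}
Let $\Gamma$ be an equilibrium state at $\mu$, of density $\bar\rho$. Then every domain $\Lambda$ satisfies
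$$F_\Lambda[U_\Lambda]\geq-p_L(\mu)|\Lambda|-\frac\alpha2\av{D(\1_\Lambda\xi,\1_{\Lambda^c}\xi)}_\Gamma-C|\partial\Lambda|.$$
\end{proposition}

\begin{proof}
Let $\Gamma'$ be any state in $\Lambda$. We use its product with $\Gamma_{\Lambda^c}$ as a trial state on $\T$, and write
$$U^\mu=U_\Lambda+U_{\Lambda^c}-\alpha D(\1_\Lambda\xi,\1_{\Lambda^c}\xi).$$
The two factors are independent, and under $\Gamma_{\Lambda^c}$ the mean of $\1_{\Lambda^c}\xi$ vanishes outside of $\partial\Lambda$. The last term therefore has expectation $O(|\partial\Lambda|)$. Lemma~\ref{lem:loc} gives
$$-p_L(\mu)V\leq\cF(\Gamma')+\av{U_\Lambda}_{\Gamma'}+\frac{|\Lambda^c|}V\cF(\Gamma)+\av{U_{\Lambda^c}}_\Gamma+C|\partial\Lambda|.$$
By translation invariance,
$$\av{U_{\Lambda^c}}_\Gamma=\frac{|\Lambda^c|}V\av{U^\mu}_\Gamma+\frac\alpha2\av{D(\1_\Lambda\xi,\1_{\Lambda^c}\xi)}_\Gamma.$$
Since $\cF(\Gamma)+\av{U^\mu}_\Gamma=-p_L(\mu)V$, the claim follows.
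\end{proof}

\subsection{A maximal inequality}

The next lemma replaces the union bound over contours. In the quantum case it accounts for the kinetic energy needed to observe them.

\begin{lemma}[Maximal inequality]\label{lem:max}
Let $\Gamma$ be a minimizer for $F[U]$. Let $(\Phi_\sigma)$ be a finite family of functions of $\omega$ such that $F[U-\Phi_\sigma]\geq F[U]$. In the quantum case, assume that they are Lipschitz in the positions and let $G_\sigma:=\sup\sum_i|\nabla_{x_i}\Phi_\sigma|^2$. Otherwise let $G_\sigma:=0$. Then, for any numbers $k_\sigma$ with $\min_\sigma k_\sigma=0$,
$$\av{\max_\sigma\big(\Phi_\sigma-G_\sigma-(1+T)k_\sigma\big)}_\Gamma\leq(1+T)\log\sum_\sigma e^{-k_\sigma}.$$
In the GP case, $\Phi_\sigma\leq0$ at every minimizer $u$.
\end{lemma}

\begin{proof}
The GP statement is immediate. In the classical case the assumption reads $\av{e^{\Phi_\sigma/T}}\leq1$. We bound the maximum of the $e^{\Phi_\sigma/T-k_\sigma}$ by their sum and apply Jensen's inequality.

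In the quantum case, let $\mathcal H$ be the reference Hamiltonian plus $U-F[U]$, and set
$$a_\sigma:=\Phi_\sigma-G_\sigma-Tk_\sigma,\qquad\chi_\sigma^2:=\frac{e^{a_\sigma-k_\sigma}}{\sum_{\sigma'}e^{a_{\sigma'}-k_{\sigma'}}}.$$
Then $\sum_\sigma|\nabla\chi_\sigma|^2$ is a quarter of the variance of $\nabla\Phi_\sigma$ for the weights $\chi_\sigma^2$. Hence it is at most $\sum_\sigma\chi_\sigma^2G_\sigma$, and the IMS formula gives
$$\mathcal H-\sum_\sigma\chi_\sigma^2a_\sigma\geq\sum_\sigma\chi_\sigma\big(\mathcal H-\Phi_\sigma+Tk_\sigma\big)\chi_\sigma.$$
The map $\Psi\mapsto(\chi_\sigma\Psi)_\sigma$ is an isometry into a direct sum of Fock spaces, so it preserves the entropy. We apply the Gibbs variational principle in the direct sum to the image of $\Gamma$. Since $\av{\mathcal H}_\Gamma-TS(\Gamma)=0$, we find
$$\av{\sum_\sigma\chi_\sigma^2a_\sigma}_\Gamma\leq T\log\sum_\sigma e^{-k_\sigma}.$$
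Finally, pointwise,
$$\sum_\sigma\chi_\sigma^2a_\sigma=\log\sum_\sigma e^{a_\sigma-k_\sigma}+\sum_\sigma\chi_\sigma^2(k_\sigma+\log\chi_\sigma^2)\geq\max_\sigma(a_\sigma-k_\sigma)-\log\sum_\sigma e^{-k_\sigma}.\qedhere$$
\end{proof}

\section{Coarse graining}\label{sec:coarse}

We fix a coexistence point. From now on $o(1)$ denotes a quantity which tends to $0$ as $\gamma\to0$, uniformly in the states, the domains and large $L$. If $T>0$, the actual temperature may at the same time tend to $T$, while $f$ and $p_0$ always refer to $T$. This will give the last assertion of Theorem~\ref{thm:main}.

\subsection{The van der Waals functional}

We tile $\T$ by \emph{cells} $Q$ of side $\ell=\lceil\gamma^{-1/2}\rceil$ and define the coarse density
$$\varrho(x):=\frac1{|Q|}\int\sum_{z\in Q}\theta_z^2\,d\omega\qquad\text{for }x\in Q.$$
It differs from $\omega(Q)/|Q|$ by $O(1/\ell)$, and both lie in a fixed interval $[0,\rho_{\max}]$. Since $\gamma\ell\to0$ and $J$ is Riemann integrable, unions of cells $X,Y$ satisfy
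\begin{equation}\label{eq:disc}
D(\1_X\omega,\1_Y\omega)=D(\1_X\varrho,\1_Y\varrho)+o(1)|Y|.
\end{equation}
The same holds when one of the two measures is the Lebesgue measure.

Let $P_*$ be the number such that
$$\Psi(\rho):=f(\rho)-\frac\alpha2\rho^2-\mu_*\rho+P_*$$
is non-negative and vanishes exactly at $\rho_\pm$. The Lipschitz function $\psi(\rho):=\min_{\rho'}\{\Psi(\rho')+|\rho-\rho'|\}$ has the same zeros. We define
$$\cE_B:=\int_B\psi(\varrho)+\frac\alpha4\iint_{B\times B}J_\gamma(x-y)\big(\varrho(x)-\varrho(y)\big)^2,\qquad\cE:=\cE_\T.$$

The function $g(\rho):=\psi(\rho)+\frac\alpha2\rho^2+\mu_*\rho-P_*$ is continuous and $g\leq f$. By compactness, for every $\delta>0$ there are finitely many $\lambda_j$ such that $g(\rho)\leq\delta+\max_j\{\lambda_j\rho-p_0(\lambda_j)\}$ on $[0,\rho_{\max}]$. The particle number is conserved, so in the partition function we may bound the exponential of this maximum by a sum. Since $F_Q[-\lambda N]=-|Q|(p_0(\lambda)+o(1))$, we conclude that
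\begin{equation}\label{eq:cell}
F_Q\big[-|Q|\,g(N/|Q|)\big]\geq-o(1)|Q|.
\end{equation}

The following is a version of the theorem of Lebowitz, Penrose and Lieb.

\begin{lemma}[Van der Waals limit]\label{lem:LP}
Let $\Gamma$ be an equilibrium state of density $\bar\rho$ at $\mu$, with $|\mu-\mu_*|\leq1$. Then $|p_L(\mu)-P_*|\leq C|\mu-\mu_*|+o(1)$ and, for both signs,
\begin{equation}\label{eq:apriori}
\frac{\av{\cE}_\Gamma}V+(\mu-\mu_*)(\rho_\pm-\bar\rho)\leq o(1).
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:split}, \eqref{eq:cell} and~\eqref{eq:disc},
$$-p_L(\mu)\geq\frac{\av{\cE}_\Gamma}V-P_*-(\mu-\mu_*)\bar\rho-o(1).$$
For the opposite bound, we put in each cell an independent copy of the reference minimizer at chemical potential $\mu+\alpha\rho_\pm$. With $\xi=\omega-\rho_\pm dx$, independence and~\eqref{eq:disc} give $\av{D(\xi,\xi)}\geq-o(1)V$. By~\eqref{eq:UL} with $\Lambda=\T$,
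$$p_L(\mu)\geq p_0(\mu+\alpha\rho_\pm)-\frac\alpha2\rho_\pm^2-o(1)\geq P_*+(\mu-\mu_*)\rho_\pm-o(1).\qedhere$$
\end{proof}

\subsection{Decoupling along a corridor}

\begin{proposition}[Decoupling]\label{prop:dec}
Let $\mu_-,\mu_0,\mu_+$ be equal to $\mu_*+o(1)$. Let $\Gamma_\pm$ be equilibrium states at $\mu_\pm$, of densities $\bar\rho_\pm$, and let $m_\pm:=\av{|\varrho(x)-\bar\rho_\pm|}_{\Gamma_\pm}$. Partition $\T$ into three unions of cells $\Lambda_+,\Lambda_-,B$, such that the distance between $\Lambda_+$ and $\Lambda_-$ exceeds the range of $J_\gamma$. Define
\begin{multline}\label{eq:Phi}
\Phi:=\cE_B-C\sum_\pm\int_{\Lambda_\pm}dx\int_Bdy\,J_\gamma(x-y)\Big[(\varrho(x)-\bar\rho_\pm)^2+m_\pm\Big]\\
+\sum_\pm(\mu_\pm-\mu_0)\int_{\Lambda_\pm}(\varrho-\bar\rho_\pm)-\eps_\gamma|B|.
\end{multline}
For suitable $C$ and $\eps_\gamma=o(1)$, we have $F[U^{\mu_0}-\Phi]\geq F[U^{\mu_0}]$.
\end{proposition}

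It is essential that no error is proportional to the volumes of $\Lambda_\pm$.

\begin{proof}
Let $U_\pm$ be given by~\eqref{eq:UL} with the data $(\Lambda_\pm,\mu_\pm,\bar\rho_\pm)$, and let $\widetilde U:=U_++U_--\int_Bg(\varrho)$. Every face of $\Lambda_\pm$ is a face of a cell of $B$, so $|\partial\Lambda_\pm|\leq C|B|/\ell$. We apply~\eqref{eq:split} to $\Lambda_\pm$ and the cells of $B$. Proposition~\ref{prop:domain}, \eqref{eq:cell} and~\eqref{eq:disc} then give
\begin{equation}\label{eq:Ftilde}
F[\widetilde U]\geq-\sum_\pm\Big(p_L(\mu_\pm)|\Lambda_\pm|+Cm_\pm D(\1_{\Lambda_\pm},\1_B)\Big)-o(1)|B|.
\end{equation}
In $U^{\mu_0}-\widetilde U$, the interactions within $\Lambda_+$ and within $\Lambda_-$ cancel exactly:
\begin{multline*}
U^{\mu_0}-\widetilde U=\int_Bg(\varrho)-\frac\alpha2D(\1_B\omega,\1_B\omega)-\mu_0\,\omega(B)+\sum_\pm(\mu_\pm-\mu_0)\,\omega(\Lambda_\pm)\\
-\alpha\sum_\pm\Big(D\big(\1_{\Lambda_\pm}\omega,\1_B(\omega-\bar\rho_\pm)\big)+\frac{\bar\rho_\pm^2}2D(\1_{\Lambda_\pm},\1_B)\Big).
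\end{multline*}
We may replace $\omega$ by $\varrho$ here, at a cost $o(1)|B|$. After completing squares and using $p_L(\mu_0)=P_*+o(1)$, the right side becomes
\begin{multline*}
\cE_B-p_L(\mu_0)|B|+\sum_\pm(\mu_\pm-\mu_0)\int_{\Lambda_\pm}\varrho+o(1)|B|\\
+\frac\alpha2\sum_\pm\int_{\Lambda_\pm}dx\int_Bdy\,J_\gamma(x-y)\Big[(\varrho(x)-\varrho(y))^2-(\varrho(x)-\bar\rho_\pm)^2\Big].
\end{multline*}
Together with~\eqref{eq:Ftilde}, this shows that
$$F[U^{\mu_0}-\Phi]\geq-p_L(\mu_0)|B|-\sum_\pm\big(p_L(\mu_\pm)+(\mu_0-\mu_\pm)\bar\rho_\pm\big)|\Lambda_\pm|.$$
Since $\bar\rho_\pm$ is a subgradient of $p_L$ at $\mu_\pm$, the right side is at least $-p_L(\mu_0)V$.
\end{proof}

\subsection{The cost of an interface}

Let $K$ be a large constant, and let $R$ be the first multiple of $\ell$ above $K/\gamma$. We assume that the range of $J_\gamma$ is less than $R/2$, and that $L$ is a multiple of $R$. We tile $\T$ by $M=V/R^d$ \emph{blocks} $b$ of side $R$. We call $b^*$ the concentric cube of side $3R$, and set
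$$e_b:=R^{-d}\cE_{b^*},\qquad\text{so that}\qquad R^d\sum_be_b\leq3^d\cE.$$
The constants $C,c$ do not depend on $K$. Let $\pi(\rho)$ be the point of $\{\rho_-,\rho_+\}$ closest to $\rho$. The next lemma is an isoperimetric estimate of a kind familiar for nonlocal interface energies~\cite{AB}.

\begin{lemma}[Interface energy]\label{lem:cost}
The smaller of the two sets $b^*\cap\{\pi(\varrho)=\rho_\pm\}$ has volume at most $CR^d\big(e_b+(Ke_b)^{\frac d{d-1}}\big)$. Consequently, for every $\delta>0$,
\begin{equation}\label{eq:cost}
\min_\pm\fint_{b^*}|\varrho-\rho_\pm|\leq\delta+C_\delta\,e_b+C(Ke_b)^{\frac d{d-1}}.
\end{equation}
\end{lemma}

\begin{proof}
If $\pi(\rho)\neq\pi(\rho')$, then $(\rho-\rho')^2+\psi(\rho)+\psi(\rho')\geq c$, by compactness. Hence
$$\iint_{b^*\times b^*}J_\gamma(x-y)\,\1\big(\pi(\varrho(x))\neq\pi(\varrho(y))\big)\leq C\cE_{b^*}.$$
Cut $b^*$ into equal cubes of side comparable to $1/\gamma$, so small that $J_\gamma(x-y)\geq c\gamma^d$ when $x,y$ lie in the same or in adjacent cubes. In each cube, replace $\pi(\varrho)$ by its majority value. This changes it on a set of volume at most $C\cE_{b^*}$. Two adjacent cubes with different majorities contribute at least $c\gamma^{-d}$ to the integral. The new interface therefore has area at most $C\gamma\cE_{b^*}$, and the first claim follows from the relative isoperimetric inequality in a cube. For the second, we use $|\rho-\pi(\rho)|\leq\delta+C_\delta\psi(\rho)$.
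\end{proof}

\section{Contours: Proof of Theorem~\ref{thm:main}}\label{sec:contours}

We choose the parameters in the following order: $\zeta$ small, $K$ large, $\gamma$ small, and $L$ large. The constants $C,c$ do not depend on $\zeta$, whereas the terms $o(1)$ may depend on $\zeta$ and $K$.

\subsubsection*{Step 1. Three equilibrium states.}
By~\eqref{eq:apriori}, the density is at most $\rho_-+o(1)$ at $\mu_*-1$, and at least $\rho_+-o(1)$ at $\mu_*+1$. We can thus find equilibrium states $\Gamma_-,\Gamma_0,\Gamma_+$, at chemical potentials $\mu_-\leq\mu_0\leq\mu_+$, with the densities
$$\bar\rho_-=\rho_-+\zeta,\qquad\bar\rho_0=\frac{\rho_-+\rho_+}2,\qquad\bar\rho_+=\rho_+-\zeta.$$
By~\eqref{eq:apriori} again, the three chemical potentials equal $\mu_*+o(1)$, and $\av\cE=o(1)V$ in the three states. Hence $\av{|\varrho-\pi(\varrho)|}=o(1)$. In view of the values of $\bar\rho_\pm$, this gives
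\begin{equation}\label{eq:m}
m_\pm\leq2\zeta+o(1).
\end{equation}
Our goal is to prove that $\mu_+-\mu_-\leq C/(\zeta V)$.

\subsubsection*{Step 2. Labels and contours.}
Given $\omega$, we give a block the label $\sigma_b=\pm$ if $\fint_{b^*}|\varrho-\rho_\pm|\leq\zeta$, and the label $\sigma_b=0$ otherwise. For small $\zeta$ this is well defined, and the labeling is \emph{admissible}: two blocks which touch never have opposite signs. By~\eqref{eq:cost} with $\delta=\zeta/3$, we can choose $K$ so large that
\begin{equation}\label{eq:bad}
\sigma_b=0\quad\Longrightarrow\quad e_b\geq\frac{c\,\zeta^{1-1/d}}K.
\end{equation}

We identify the blocks with the points of a discrete torus, equipped with the sup-distance. For an admissible labeling $\sigma$, let $\Sigma(\sigma)$ be the set of blocks with label $0$, and $|\Sigma(\sigma)|$ their number. We join two such blocks when their distance is at most $7$. The connected components are the \emph{contours}. Let $\mathcal S_n$ be the set of admissible labelings all of whose contours have diameter at least $n$.

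At most $C^k$ possible contours with $k$ blocks contain a given block, and a contour of diameter at least $n$ has $k>n/7$. A given set $\Sigma$ carries at most $2\cdot2^{3^d|\Sigma|}$ admissible labelings. For a large enough constant $k_0=k_0(d)$ we therefore have
\begin{equation}\label{eq:count}
\sum_{\sigma\in\mathcal S_n}e^{-k_0|\Sigma(\sigma)|}\leq2\exp\big(Me^{-n}\big).
\end{equation}

\begin{lemma}[Erasing small contours]\label{lem:erase}
Let $\sigma$ be admissible and $0\leq n\leq\lceil\log M\rceil$, with $M$ large. There is $\sigma^n\in\mathcal S_n$ whose contours are those of $\sigma$ of diameter at least $n$, and which agrees with $\sigma$ within distance $3$ of these contours. It differs from $\sigma$ on at most $\sum(m+3)^d$ blocks, where the sum runs over the erased contours and $m$ is their diameter.
\end{lemma}

\begin{proof}
Replace the labels $0$ by $+$, and call a nearest neighbor bond \emph{broken} if its ends have opposite signs. Each broken bond has an end in $\Sigma(\sigma)$, so it belongs to a unique contour. Every plaquette contains an even number of broken bonds, all belonging to the same contour.

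Consider a contour of diameter $m<n$, viewed in $\Z^d$. Its broken bonds form a closed $\Z/2\Z$-valued one-form, supported in a box of diameter at most $m+2$. They are therefore the edge boundary of a set $I$. Since $d\geq2$, the complement of the box is connected, and we can take $I$ inside the box. We flip the signs on $I$, for each such contour in turn, and then restore the label $0$ on the remaining contours.

The $3$-neighborhood of a remaining contour is connected, stays away from the erased contours, and is too large to fit in one of the boxes. Hence it meets no set $I$, and its labels are unchanged. The only broken bonds left are those of the remaining contours, so the new labeling is admissible.
\end{proof}

\subsubsection*{Step 3. The gain from a contour.}
Let $\sigma$ be any admissible labeling, and let $r$ be a multiple of $\ell$ in $[R,2R]$. Let $B$ be the set of points within sup-distance $r$ of the blocks of $\Sigma(\sigma)$. Let $\Lambda_\pm$ be the part of $B^c$ covered by blocks with label $\pm$. Then $|B|\leq5^dR^d|\Sigma(\sigma)|$, and Proposition~\ref{prop:dec} applies to this partition. We define $\Phi_\sigma$ as the \emph{average over $r$} of the functions~\eqref{eq:Phi}. By concavity,
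$$F[U^{\mu_0}-\Phi_\sigma]\geq F[U^{\mu_0}].$$

The function $\Phi_\sigma$ depends only on the cell masses $\int_Q\varrho$, with bounded partial derivatives. At distance more than $3R$ from $\Sigma(\sigma)$, these derivatives are the same for neighboring cells. Hence $\nabla_{x_i}\Phi_\sigma$ is bounded, and it vanishes unless $x_i$ is within distance $1$ of the boundary of a cell and within distance $4R$ of $\Sigma(\sigma)$. This gives
\begin{equation}\label{eq:G}
G_\sigma\leq CR^d|\Sigma(\sigma)|/\ell.
\end{equation}

We now evaluate $\Phi_\sigma$ at a configuration $\omega$, with $\sigma$ equal to the labeling $\sigma^n$ obtained from that of $\omega$ by Lemma~\ref{lem:erase}. We write $\Sigma^n=\Sigma(\sigma^n)$. The corridor $B$ contains $b^*$ for every $b\in\Sigma^n$, so~\eqref{eq:bad} gives
$$\cE_B\geq c\,\zeta^{1-1/d}\,\frac{R^d}K|\Sigma^n|.$$
Consider next the double integrals in~\eqref{eq:Phi}. Two points $x,y$ within the range of $J_\gamma$ are separated by the boundary of $B$ for at most a fraction $C/K$ of the values of $r$. When they are, the block containing $x\in\Lambda_\pm$ is within distance $3$ of $\Sigma^n$. It therefore has the label $\pm$ in the original labeling of $\omega$. With~\eqref{eq:m}, the average of the double integrals is thus at most
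$$C\zeta\,\frac{R^d}K|\Sigma^n|.$$
For small $\zeta$ this is less than half of the lower bound on $\cE_B$, because $\zeta\ll\zeta^{1-1/d}$.

Set $\tau:=c\,\zeta^{1-1/d}R^d/K$, with a smaller constant $c$. Note that $\tau\to\infty$ as $\gamma\to0$. For small $\gamma$, the terms $\eps_\gamma|B|$, $G_\sigma$ and $(1+T)k_0|\Sigma^n|$ are negligible, and we obtain
\begin{equation}\label{eq:gain}
\Phi_{\sigma^n}-G_{\sigma^n}-(1+T)k_0|\Sigma^n|\geq\tau|\Sigma^n|+\sum_\pm|\mu_\pm-\mu_0|\Big(\zeta|\Lambda_\pm|-\int_{\Lambda_\pm}|\varrho-\rho_\pm|\Big).
\end{equation}
Here and below, the average over $r$ is understood.

\subsubsection*{Step 4. Induction on the size of the contours.}
All expectations are now taken in $\Gamma_0$. For the partition associated with $\sigma^n$, let
$$\Delta_n:=\frac1V\av{|B|+\sum_\pm\int_{\Lambda_\pm}|\varrho-\rho_\pm|}.$$
Since the density of $\Gamma_0$ is $(\rho_-+\rho_+)/2$, we have $\av{|\Lambda_\pm|}\geq(\frac12-C\Delta_n)V$. We apply Lemma~\ref{lem:max} to the family $(\Phi_\sigma)_{\sigma\in\mathcal S_n}$, with $k_\sigma=k_0|\Sigma(\sigma)|$. By~\eqref{eq:count} and~\eqref{eq:gain},
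\begin{equation}\label{eq:key}
\Delta_n\leq c\zeta\quad\Longrightarrow\quad\tau\av{|\Sigma^n|}+\frac\zeta4(\mu_+-\mu_-)V\leq C\big(1+Me^{-n}\big).
\end{equation}

We claim that
\begin{equation}\label{eq:Delta}
\Delta_n\leq o(1)+\frac CM\sum_{m<n}(m+3)^d\av{|\Sigma^m|}.
\end{equation}
Indeed, $\av{|B|}=o(1)V$ by~\eqref{eq:bad} and $\av\cE=o(1)V$. A block with $\sigma^n_b=\sigma_b\neq0$ contributes at most $CR^d(\delta+C_\delta e_b+Ke_b)$, by~\eqref{eq:cost}. As $\delta$ is arbitrary, these blocks contribute $o(1)V$ in total. The remaining blocks are counted by Lemma~\ref{lem:erase}, since there are at most $|\Sigma^m|$ contours of diameter $m$.

Let $n\leq\lceil\log M\rceil$, and assume that the conclusion of~\eqref{eq:key} holds for all $m<n$. Then~\eqref{eq:Delta} gives
$$\Delta_n\leq o(1)+\frac C\tau\Big(1+\frac{n^{d+1}}M\Big).$$
The right side is at most $c\zeta$ for small $\gamma$, uniformly in $n$ and $L$. By induction, the conclusion of~\eqref{eq:key} holds for all $n\leq\lceil\log M\rceil$. The last value of $n$ gives
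$$\boxed{\mu_+-\mu_-\leq\frac C{\zeta V}.}$$

\subsubsection*{Step 5. Thermodynamic limit.}
We fix $\gamma$ and let $L\to\infty$. Along a subsequence, $\mu_-$ and $\mu_+$ converge to a common limit $\mu_\gamma=\mu_*+o(1)$. Since $\bar\rho_\pm$ is a subgradient of $p_L$ at $\mu_\pm$, both numbers are subgradients of $p_\gamma$ at $\mu_\gamma$. Thus
$$\partial_-p_\gamma(\mu_\gamma)\leq\rho_-+\zeta,\qquad\partial_+p_\gamma(\mu_\gamma)\geq\rho_+-\zeta.$$
Conversely, by~\eqref{eq:apriori} every equilibrium state at $\mu_*+o(1)$ satisfies $\av{\psi(\varrho)}=o(1)$. Its density therefore lies in $[\rho_--o(1),\rho_++o(1)]$, and so do $\partial_\pm p_\gamma(\mu_\gamma)$. This proves Theorem~\ref{thm:main}, together with its analogue in the GP case.\qed

\section{Freezing in Gross-Pitaevskii theory}\label{sec:GP}

\subsection{Identification of the fluid: Proof of Theorem~\ref{thm:GP}}

We first remove the constraint $u\leq u_{\max}$. We then show that the low density phase is exactly the constant.

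\subsubsection*{Step 1. A bound uniform in $\gamma$.}
Let $u\geq0$ be an unconstrained minimizer on $\T$, with $\mu$ in a bounded set. We multiply the GP equation by $\chi^2u$, where $\chi(x)=e^{-\eps\gamma\operatorname{dist}(x,z)}$, and obtain
$$\int\chi^2u^2\,(w_\gamma*u^2)\leq C\int\chi^2u^2.$$
Within the range of $w_\gamma$ we have $|\chi(x)/\chi(y)-1|\leq C\eps$. By stability, the left side is therefore at least
$$D_{w_\gamma}(\chi u^2,\chi u^2)-C\eps\int\chi^2u^4\geq(\alpha'-\alpha-C\eps)\int\chi^2u^4.$$
For a small fixed $\eps$ we deduce that $\int\chi^2u^2\leq C\int\chi^2$ for every $z$. Hence $J_\gamma*u^2\leq C$.

We repeat the argument with $\chi=e^{-\eps\operatorname{dist}(x,z)}$, now treating $\alpha J_\gamma*u^2$ as a bounded potential, and find $|h|*u^2\leq C$. Then $-\Delta u\leq(C-au^2)u$, so that $au^2\leq C$.

The same bound holds for the reference system. For $u_{\max}$ large, the constraint thus has no effect on the minimizers with $|\mu-\mu_*|\leq1$, nor on $f$ over $[0,\rho_++1]$. Elsewhere it can only increase $f$. Hence Section~\ref{sec:contours} applies, and the density jumps at $\mu_\gamma$.

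\subsubsection*{Step 2. Minimizers have no contours.}
In the GP case, Lemma~\ref{lem:max} allows us to replace the right side of~\eqref{eq:key} by $0$. Taking $n=0$, we find $\mu_-=\mu_0=\mu_+$. By~\eqref{eq:gain}, no minimizer at $\mu_0$ then has a block with label $0$. Since $\Gamma_-$ has density $\rho_-+\zeta$, there is a minimizer $u$ all of whose labels are $-$. Its translates have the same property, since they have the same mass.

We apply Proposition~\ref{prop:dec} with $\Lambda_+=\emptyset$, now taking for $\Gamma_-$ the average of the translates of $u$. By~\eqref{eq:apriori} and~\eqref{eq:cost}, this state has $\bar\rho_-=\rho_-+o(1)$ and $m_-=o(1)$. Let
$$X:=\max_b\fint_{b^*}(\varrho-\rho_-)^2\leq C\zeta.$$
We take for $B$ the $r$-neighborhood of a single block $b$, and average the inequality $\Phi\leq0$ over $r$ as before. This gives $e_b\leq CX/K+o(1)$ for every $b$.

Set $v_0:=\int v$, and note that $v_0\geq\alpha'>\alpha$ by stability. Since $\rho_-<\rho_c(v)$, we have $\Psi(\rho)=\frac12(v_0-\alpha)(\rho-\rho_-)^2$ near $\rho_-$. Hence $(\rho-\rho_-)^2\leq C\psi(\rho)+C\1(\pi(\rho)=\rho_+)$. Lemma~\ref{lem:cost} now yields
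$$X\leq\frac CKX+CX^{\frac d{d-1}}+o(1).$$
For $\zeta$ small and $K$ large, this forces $X=o(1)$.

Let $\rho:=\mu_0/(v_0-\alpha)=\rho_-+o(1)$ be the density of the constant solution, and let $\xi:=u^2-\rho$. We have proved that $\|J_\gamma*\xi\|_{L^\infty}=o(1)$.

\subsubsection*{Step 3. The minimizer is constant.}
Fix $\rho_1\in(\rho_-,\rho_c(v))$, and $\vartheta<1$ such that $\rho_1/\vartheta\leq\rho_c(v)$. Multiplying the density by $1/\vartheta$ in~\eqref{eq:fluid}, we see that
\begin{equation}\label{eq:margin}
\vartheta\int|\nabla\sqrt n|^2+\frac12D_v(n-\rho',n-\rho')\geq0
\end{equation}
for every $0<\rho'\leq\rho_1$ and every $n\geq0$ with $n-\rho'$ compactly supported.

Let $t$ be a large length, independent of $\gamma$. Let $0\leq\chi_z\leq1$ be a cut-off function supported in the cube of side $t$ centered at $z$. We take it equal to $1$ at distance $\sqrt t$ from the boundary, with $|\nabla\chi_z|^2\leq C(1-\chi_z)/t$. We apply~\eqref{eq:margin} to
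$$\rho'=\rho+q(z),\qquad q:=\frac\alpha{v_0}J_\gamma*\xi,\qquad n=\chi_zu^2+(1-\chi_z)\rho'.$$
This is allowed by Step 2. The Cauchy-Schwarz inequality gives
$$|\nabla\sqrt n|^2\leq\chi_z|\nabla u|^2+\frac{(\xi-q(z))^2|\nabla\chi_z|^2}{4(1-\chi_z)\rho'}.$$
We integrate over $z$ and divide by $t^d$. Since $q$ is a convolution of $\xi$ at the scale $1/\gamma\gg t$, we obtain
$$\vartheta\int|\nabla u|^2+\frac12D_v(\xi,\xi)-v_0\int q\,\xi+\frac{v_0}2\int q^2\geq-\big(Ct^{-1/2}+o(1)\big)\|\xi\|_{L^2}^2.$$
We have $v_0\int q\xi=\alpha D(\xi,\xi)$. Moreover $v_0\int q^2\leq\alpha D(\xi,\xi)$, because convolution with $J_\gamma$ is an operator between $0$ and $1$, and $\alpha<v_0$. Hence
$$\vartheta\int|\nabla u|^2+\frac12D_{w_\gamma}(\xi,\xi)\geq-\big(Ct^{-1/2}+o(1)\big)\|\xi\|_{L^2}^2.$$

On the other hand, $u$ is a minimizer, so $\int|\nabla u|^2+\frac12D_{w_\gamma}(\xi,\xi)\leq0$. We also have $\widehat{w_\gamma}(k)+C|k|^2\geq c$ uniformly in $\gamma$. Since $u$ is bounded, this gives $\|\xi\|_{L^2}^2\leq C\int|\nabla u|^2$. Altogether,
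$$(1-\vartheta)\int|\nabla u|^2\leq C\big(t^{-1/2}+o(1)\big)\int|\nabla u|^2.$$
For $t$ large and $\gamma$ small, we conclude that $\xi=0$.

Thus $p_L(\mu_0)=\mu_0^2/(2\int w_\gamma)$. Letting $L\to\infty$, we find $\mu_\gamma\leq\mu_c(w_\gamma)$. Since $p_\gamma$ is smooth on $(0,\mu_c(w_\gamma))$ and has a corner at $\mu_\gamma>0$, there is equality.\qed

\subsection{Construction of examples: Proof of Proposition~\ref{prop:ex}}

The mechanism is Landau's resonance between three wave vectors which sum to zero. Let $\mathcal K$ be the set of vertices of a regular hexagon inscribed in a unit circle centered at the origin, and let $\phi(x)=\sum_{k\in\mathcal K}e^{ik\cdot x}$. Let $\mathcal L\subset\R^d$ be a lattice whose dual contains $\mathcal K$, and let $\mathcal C$ be a symmetric unit cell.

\subsubsection*{Step 1. A periodic problem.}
For $\mathcal L$-periodic $n\geq0$, with Fourier coefficients $n_k$, let
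$$I(n)=\fint|\nabla\sqrt n|^2,\qquad Y(n)=\sum_{k\in\mathcal K}|n_k|^2,\qquad W_\rho(n)=\frac12\fint(n-\rho)^2-\frac47Y(n).$$
From $Y\leq6n_0^2$ and Parseval's identity we get $Y\leq\frac67\fint n^2$. We also have $Y\leq24\,n_0I$. Using the first bound when $n_0\geq200\rho$, and the second otherwise, we find
\begin{equation}\label{eq:coer}
C\rho\,I(n)+W_\rho(n)\geq\frac1{200}\fint(n-\rho)^2.
\end{equation}
Hence $\rho_*:=\sup\{\rho:I+W_\rho\geq0\}$ is positive.

The Hessian of $I+W_\rho$ at the constant is positive definite for $\rho<7/2$. At $\rho=7/2$, the function $n=\rho(1+t\phi)$ gives $I+W_\rho=-\frac32\rho t^3+O(t^4)$. Therefore $\rho_*<7/2$.

For $\rho>\rho_*$ the minimum of $I+W_\rho$ is negative. By elliptic estimates, minimizers converge in $C^1$, along a sequence $\rho\downarrow\rho_*$, to a minimizer $n_*$ with $I(n_*)+W_{\rho_*}(n_*)=0$. This limit is not constant, since the Hessian is positive definite at $\rho_*$. Differentiating the energy of $tn_*$ at $t=1$, we see that its mean $\rho_2$ satisfies $\rho_*(\rho_2-\rho_*)=I(n_*)>0$.

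\subsubsection*{Step 2. The reference potential.}
Let $j_1\geq0$ be smooth, even and compactly supported, with integral one. For small $\eta>0$ we set
$$j:=\frac{\1_{\mathcal C}}{|\mathcal C|}*\eta^dj_1(\eta\,\cdot),\qquad v:=\delta_0-\frac87\,(j*j)\,\phi.$$
The weights $|\mathcal C|\,j(x+y-z)$, $y\in\mathcal L$, sum to one. For a function $\xi$, let $\xi_z(x)$ be the average of the $\xi(x+y)$ with these weights. This is a periodic function, and
\begin{equation}\label{eq:Dv}
D_v(\xi,\xi)=\int\xi^2-\frac87\int Y(\xi_z)\,dz,\qquad\int dz\fint\xi_z^2\leq\int\xi^2.
\end{equation}
In particular, $v-\delta_0/49$ is stable. Since $\widehat j$ vanishes at the nonzero points of the dual lattice, we have $\int v=1$. For the same reason, a periodic density $n$ has the energy $I(n)+W_0(n)$ per unit volume. Using $n_*$, we obtain
\begin{equation}\label{eq:trial}
e_v(\rho_2)\leq\rho_*\rho_2-\frac{\rho_*^2}2.
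\end{equation}

We claim that, for any $0<\rho<\rho_*$, we have $\rho_c(v)\geq\rho$ when $\eta$ is small. By scaling, $(\rho/\rho_*)I+W_\rho\geq0$. A convex combination with~\eqref{eq:coer} gives $\vartheta<1$ and $0<c\leq1/2$ such that
$$\vartheta I(n)+W_\rho(n)\geq c\fint(n-\rho)^2.$$
Let $\xi=u^2-\rho$ have compact support, and apply this to $n=\rho+\vartheta\xi_z=(1-\vartheta)\rho+\vartheta(u^2)_z$. The gradients of the weights sum to zero, and are of size $\eta^{d+1}$ on a ball of radius $C/\eta$. The Cauchy-Schwarz inequality, used as in Step 3 above, therefore gives
$$\int I(\rho+\vartheta\xi_z)\,dz\leq\vartheta\int|\nabla u|^2+C\eta^2\|\xi\|_{L^2}^2.$$
After integrating over $z$, dividing by $\vartheta^2$ and using~\eqref{eq:Dv}, we arrive at
$$\int|\nabla u|^2+\frac12D_v(\xi,\xi)\geq(c-C\eta^2)\|\xi\|_{L^2}^2.$$
This is~\eqref{eq:fluid}, and the claim follows.

\subsubsection*{Step 3. The coexistence point.}
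Let $\alpha\in[1/200,1/100]$ and $\widetilde f(\rho):=e_v(\rho)-\alpha\rho^2/2$. This function equals the parabola $(1-\alpha)\rho^2/2$ up to $\rho_c(v)$, and it is everywhere at least $c\rho^2$. By~\eqref{eq:trial}, the value $\widetilde f(\rho_2)$ lies at least $\alpha(\rho_2-\rho_*)^2/2$ below the tangent to the parabola at $\rho_*$. It is thus strictly below the tangent at some $\rho_1<\rho_*$, which we can choose independently of $\eta$ and $\alpha$. We fix $\eta$ so that $\rho_c(v)>\rho_1$.

For small $\rho>0$, the tangent at $\rho$ stays below $\widetilde f$. Let $\rho_-$ be the largest $\rho\leq\rho_1$ with this property. Then $0<\rho_-<\rho_1$, and by maximality the tangent at $\rho_-$ touches $\widetilde f$ at a second point. As in Lemma~\ref{lem:rule}, there is no third contact point, except for countably many $\alpha$. Any other $\alpha$ satisfies the assumptions of Theorem~\ref{thm:GP}, with $\alpha'=1/49$.\qed

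\end{document}
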